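# A Weyl law for the resonances of generic potentials with arbitrary support, and sharp lower bounds in even dimensions

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $d\ge2$, and let $V$ be a bounded, compactly supported potential on $\mathbb R^d$. For even $d$, the resonances of $-\Delta+V$ lie on the logarithmic cover of $\mathbb C\setminus\{0\}$, whose sheets are $\Lambda_m=\{m\pi<\arg\lambda<(m+1)\pi\}$. Throughout, $m$ is a nonzero integer. For odd $d$ we take $m=1$, so that $\Lambda_1$ is the lower half-plane.

Let $n_{V,m}(r)$ count the resonances in $\Lambda_m$ with $1\le|\lambda|\le r$, with multiplicity. The finitely many smaller ones play no role. Put
$$N_{V,m}(r)=\int_1^r n_{V,m}(t)\,\frac{dt}t.$$

### Previous results

**Upper bound.** For even $d$, Vodev [V] showed that at most $C\alpha(r^d+(\log\alpha)^d)$ resonances satisfy $|\lambda|\le r$ and $|\arg\lambda|\le\alpha$, for $r,\alpha>1$.

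**General supports.** Let $d$ be even and let $K$ be compact with nonempty interior. Christiansen and Hislop [CH] proved that
$$\limsup_{r\to\infty}\frac{\log n_{V,m}(r)}{\log r}=d\quad\text{for all }m \tag{1}$$
on a dense $G_\delta$ set of real, or of complex, potentials in $L^\infty(K)$.

**Balls.** Let $K$ be a ball of radius $a$. Building on Zworski [Z] and Stefanov [St], Dinh and Vu [DV] ($d$ odd) and Cunningham [Cu] ($d$ even) proved that
$$N_{V,m}(r)\le c_da^dr^d/d+O(r^{d-1}\log r).$$
The constant $c_d$ is recalled in §6. In analytic families through a radial step potential, they obtain $n_{V,m}(r)=c_da^dr^d+O(r^{d-3/16+\varepsilon})$ outside a pluripolar set. Cunningham also shows that $\limsup r^{-d}N_{V,m}(r)=c_da^d/d$ on a dense $G_\delta$ set. These proofs rely on an explicit radial potential that attains the upper bound.

**Individual potentials, $d$ even.** Christiansen [C1] proved (1) when $V$ or $-V$ dominates a positive multiple of the indicator of a ball. For a general real $V\ne0$, let $\tilde n(r)$ count the resonances with $1/r<|\lambda|<r$ and $|\arg\lambda|<\log r$. She proved in [C2] that $\limsup \tilde n(r)/(\log r)^{1-\varepsilon}=\infty$, under an extra hypothesis if $d=4$. For smooth $V$, results of Sá Barreto and Chen allow the denominator $(\log r)(\log\log r)^{-p}$ with $p>1$; see [C2, §1].

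### New results

Let $K\subset\mathbb R^d$ be any bounded measurable set of measure $|K|>0$. Let $T(\lambda)=T_K(\lambda)$ be the operator on $L^2(K)$ with kernel
$$i\pi(2\pi)^{-d}\lambda^{d-2}\int_{S^{d-1}}e^{i\lambda x\cdot\omega}e^{-i\lambda y\cdot\omega}\,d\omega .$$
Write $s_j$ for singular values, and define
$$F_K(\lambda)=\sum_j\log\bigl(1+s_j(T_K(\lambda))\bigr),\qquad \mathcal N_K(r)=\frac1{2\pi}\int_0^\pi F_K(re^{i\theta})\,d\theta .$$

**Theorem 1.** *Let $d\ge2$.*

**(a)** *We have $\mathcal N_K(r)=O(r^d)$ and $\liminf r^{-d}\mathcal N_K(r)\ge\kappa_d|K|$, where $\kappa_d>0$ depends only on $d$. For every $V\in L^\infty(K;\mathbb C)$ and every $m$,*
$$N_{V,m}(r)\le\mathcal N_K(r)+O(r^{d-1}).$$

**(b)** *There is a compactly supported probability measure $\mathbb P$ on $L^\infty(K;\mathbb R)$ with the following property. For every $V_0\in L^\infty(K;\mathbb C)$ and $\mathbb P$-almost every $Z$, the potential $V=V_0+Z$ satisfies*
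$$N_{V,m}(r)=\mathcal N_K(r)+O(r^{d-1}\log r)\quad\text{for all }m. \tag{2}$$
*In particular, $n_{V,m}(r)\asymp r^d$ for all large $r$.*

**(c)** *For $\mathbb F=\mathbb R$ or $\mathbb C$, there is a dense $G_\delta$ subset of $L^\infty(K;\mathbb F)$ on which, for all $m$,*
$$\limsup r^{-d}N_{V,m}(r)=\limsup r^{-d}\mathcal N_K(r).$$
*On this set, $\limsup r^{-d}n_{V,m}(r)\ge d\kappa_d|K|$.*

**(d)** *If $K$ is a convex body, then (b) also holds, with remainder $O(r^{d-1}\log^2r)$, for a measure carried by functions in $C^\infty(\mathbb R^d;\mathbb R)$ supported in $K$.*

**(e)** *If $K$ is a ball of radius $a$, then $\mathcal N_K(r)=c_da^dr^d/d+O(r^{d-1}\log r)$, and (2) implies*
$$n_{V,m}(r)=c_da^dr^d+O\bigl(r^{d-1/2}(\log r)^{1/2}\bigr).$$

Part (b) says that (2) is *prevalent* in the sense of [HSY], among both real and complex potentials. Thus the order of growth in (1) is replaced by an asymptotic law, for every support. Part (c) implies the main theorem of [CH], and extends Cunningham's generic theorem from balls to all $K$. Some exceptional set is necessary, since there are nonzero complex potentials without resonances [C3].

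The next two theorems require no genericity.

**Theorem 2.** *Let $d$ be even, and let $V\neq0$ be any real, bounded, compactly supported potential. There are $c,C>0$ such that, for every large $r$,*
$$n_{V,m}(r)\ge cr^d$$
*for all but at most $Cr^{d-1}$ of the integers $m$ with $0<|m|\le e^{cr}$.*

Summing over sheets shows that Vodev's bound is sharp for every real $V\ne0$ in the range $C'r^{d-1}\le\alpha\le e^{cr}$: the count is $\asymp\alpha r^d$. Taking the angle $\log r$ and the radius $(\log r/C')^{1/(d-1)}$ gives
$$\tilde n(r)\ge c(\log r)^{2+1/(d-1)}\quad\text{for all large }r,$$
with no extra hypothesis when $d=4$.

**Theorem 3.** *Let $d$ be even, and let $V\ne0$ be bounded, compactly supported and complex-valued. Suppose there are $\delta>0$ and a bounded open set $O$, possibly empty, such that $\operatorname{Re}V\ge\delta|V|$ outside $O$ and $\operatorname{Re}V\ge\delta$ near $\partial O$. Then $n_{\pm V,m}(r)\asymp r^d$ for every $m$ and all large $r$.*

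Taking $O=\emptyset$ covers every nonzero potential of fixed sign, and sharpens [C1].

I do not prove that $r^{-d}\mathcal N_K(r)$ converges for general $K$. Also, the exceptional sheets in Theorem 2 depend on $r$, so that theorem gives no bound on a prescribed sheet.

The determinant reduction below comes from [CH], following Froese. The use of complex symmetry to bound determinants from below under random multiplicative perturbations is an idea from work of Hager and Sjöstrand; see [Sj]. Here it enters through a second variation. The use of the imaginary axis in Theorem 3 comes from [C1].

## 2. Determinants

We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms. Let $R_0(\lambda)=(-\Delta-\lambda^2)^{-1}$ and $R=1_KR_0(\lambda)1_K$. Both $R$ and $T$ have symmetric kernels. We use the standard estimate, valid for any ball $B$,
$$\|R_0(\lambda)\|_{L^2(K)\to H^j(B)}\le C|\lambda|^{j-1}\qquad(j=0,1;\ \operatorname{Im}\lambda\ge0,\ |\lambda|\ge1). \tag{3}$$

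If $\|V\|_\infty\le b$ and $|\lambda|\ge r_0=C(1+b)$, then $b\|R\|\le1/2$. In this region set
$$W=(I+VR)^{-1}V,\qquad f_{V,m}(\lambda)=\det(I-mWT).$$
Then $\|W\|\le2b$, and $f_{V,m}$ is holomorphic near $\{\operatorname{Im}\lambda\ge0,\ |\lambda|\ge r_0\}$.

We have $R(e^{im\pi}\lambda)=R-mT$ and $I+V(R-mT)=(I+VR)(I-mWT)$. Consequently the zeros of $f_{V,m}$ with $\operatorname{Im}\lambda>0$ and $|\lambda|\ge r_0$ correspond, with multiplicity, to the resonances $e^{im\pi}\lambda\in\Lambda_m$. See [CH, §2]; the same identities hold for odd $d$ and $m=1$. Note that $r_0$ does not depend on $m$.

For $t>0$ we have $T(t)=R(t)-R(t)^*=i\mathcal E^*\mathcal E$, where
$$\mathcal Eu(\omega)=\bigl(\pi(2\pi)^{-d}t^{d-2}\bigr)^{1/2}\,\hat u(t\omega),\qquad\omega\in S^{d-1}.$$
Also $T(-\lambda)=(-1)^dT(\lambda)$. Hence, for $t\ge1$ and a constant $\alpha_d>0$,
$$\|T(\pm t)\|\le C/t,\qquad\|T(\pm t)\|_1=\alpha_d|K|t^{d-2}. \tag{4}$$

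For fixed $m$, it follows that $f_{V,m}(\pm t)$ has a continuous logarithm of size $O(t^{d-2})$ for large $t$. Apply the argument principle in a half-annulus and integrate in the radius, as in [CH, §3.1] or [Cu, Theorem 2.3]. This gives
$$N_{V,m}(r)=\Phi_{V,m}(r)+O(r^{d-1}),\qquad\Phi_{V,m}(r):=\frac1{2\pi}\int_0^\pi\log|f_{V,m}(re^{i\theta})|\,d\theta. \tag{5}$$

Define $T^{(\ell)}$ by replacing $e^{i\lambda x\cdot\omega}$ in the kernel of $T$ by its Taylor polynomial of degree $<\ell$. The range of $T^{(\ell)}$ consists of polynomials of degree $<\ell$. Its rank is at most $2\ell^{d-1}$, since that number bounds the dimension of such polynomials restricted to $S^{d-1}$. If $K\subset\{|x|\le a\}$, then
$$\|T-T^{(\ell)}\|_2\le C|\lambda|^{d-2}e^{2a|\lambda|}(ea|\lambda|/\ell)^\ell. \tag{6}$$
So there is $C_0\ge1$ such that
$$s_j(T)\le\|T-T^{(\ell)}\|_2\le e^{-\ell}\qquad\text{if }\ell\ge C_0(1+|\lambda|),\ j>2\ell^{d-1}. \tag{7}$$

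**Lemma 4.** *For $\lambda\in\mathbb C$ and $L\ge2$,*
$$\sum_j\log\bigl(1+L\min(1,s_j(T))\bigr)\le C(|\lambda|+\log L)^{d-1}\log L, \tag{8}$$
$$\sum_j\log\bigl(1+Ls_j(T)\bigr)\le C(|\lambda|+\log L)^d. \tag{9}$$
*In particular, $\sum_j\min(1,s_j(T))\le C(1+|\lambda|)^{d-1}$.*

*Proof.* Take $\ell_0=\lceil C_0(1+|\lambda|)+2\log L\rceil$. Each of the first $2\ell_0^{d-1}$ terms in (8) is at most $\log(1+L)$. By (7), the remaining terms sum to at most $\sum_{\ell\ge\ell_0}2(\ell+1)^{d-1}Le^{-\ell}\le C$. For (9), use $\|T\|\le e^{C(1+|\lambda|)}$ and apply (8) with $Le^{C(1+|\lambda|)}$ in place of $L$. ∎

**Lemma 5.** *Let $|\lambda|=r\ge1$. Suppose $s_j(\tilde T)\le q\,s_j(T(\lambda))$ for all $j$, and $\|Q\|\le q$. Put $M=I+Q\tilde T$ and $\tilde F=\sum_j\log(1+s_j(\tilde T))$. With constants depending only on $K$ and $q$,*
$$\log|\det M|\le\tilde F+Cr^{d-1}. \tag{10}$$
*If $M$ is invertible, put $X=\tilde TM^{-1}$ and $L=2+\|X\|$. Then $\|M^{-1}\|\le CL$, $\|X\|_1\le Cr^{d-1}L$, and*
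$$\log|\det M|\ge\tilde F-C(r+\log L)^{d-1}\log L. \tag{11}$$

*Proof.* We have $|\det M|\le\prod_j(1+qs_j(\tilde T))$ and $\log(1+qs)\le\log(1+s)+q\min(1,s)$. Together with Lemma 4, these give (10).

Next, $M^{-1}=I-QX$, so $\|M^{-1}\|\le CL$. Hence
$$s_j(X)\le CL\min(1,s_j(T)),$$
which gives the bound on $\|X\|_1$. By polar decomposition, $|\tilde T|=P\tilde T$ with $\|P\|\le1$. Then
$$(I+|\tilde T|)M^{-1}=I+(P-Q)X.$$
Taking determinants gives $e^{\tilde F}/|\det M|\le\prod_j(1+Cs_j(X))$. Now (8) gives (11). ∎

## 3. Proof of Theorem 1(a)

The upper bounds follow from (5), (9) and (10).

The function $F_K=\sup_{\|Q\|\le1}\log|\det(I+QT)|$ is continuous, and hence subharmonic on $\mathbb C$. It is also nonnegative and even. Thus $2\mathcal N_K$ is its circular mean, which is increasing and convex in $\log r$. Since $\mathcal N_K(r)=O(r^d)$, we get
$$0\le\mathcal N_K(r+1)-\mathcal N_K(r)\le Cr^{d-1}. \tag{12}$$

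For the lower bound, consider the subharmonic functions
$$v_k(\lambda)=\log\|\wedge^kT(\lambda)\|=\sum_{j\le k}\log s_j(T(\lambda))\le F_K(\lambda).$$

**Lemma 6.** *There are $\epsilon_d,\kappa_d'>0$ such that, for large $r$ and $k=\lfloor\epsilon_d|K|^{1-1/d}r^{d-1}\rfloor$,*
$$\max_{|\lambda|=er}v_k(\lambda)\ge\kappa'_d|K|r^d.$$

*Proof.* By the decay of the Fourier transform of surface measure, the kernel of $T(r)$ is bounded by $C_dr^{d-2}(r|x-y|)^{-(d-1)/2}$. Since $\int_K|x-y|^{1-d}dy\le C_d|K|^{1/d}$,
$$\|T(r)\|_2^2\le C_dr^{d-3}|K|^{1+1/d}.$$
By (4), if $\epsilon_d$ is small then
$$\sum_{j\le k}s_j(T(r))\le\sqrt k\,\|T(r)\|_2\le\tfrac12\|T(r)\|_1.$$
Using (7), we deduce
$$\tfrac12\alpha_d|K|r^{d-2}\le\sum_{j>k}s_j(T(r))\le Cr^{d-1}s_k(T(r))+o(1).$$
So $s_k(T(r))\ge c/r$, and $v_k(r)\ge-Cr^{d-1}\log r$.

Let $\ell=\lfloor(k/4)^{1/(d-1)}\rfloor$. By (6), $s_j(T(\lambda))=O(|\lambda|^\ell)$ as $\lambda\to0$, for each $j>k/2$. Hence the entire function $\wedge^kT$ vanishes at $0$ to an order $p\ge k\ell/2$. For a suitable $\kappa_d'$ and large $r$, this gives $p\ge2\kappa_d'|K|r^d$. The maximum principle for $\lambda^{-p}\wedge^kT(\lambda)$ gives $\max_{|\lambda|=er}v_k\ge p+v_k(r)$. ∎

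Since $F_K\ge0$ is subharmonic, Poisson's inequality gives $\max_{|\lambda|=er}F_K\le6\mathcal N_K(2er)$. This completes the proof of (a).

## 4. The second variation

By (11), a determinant is nearly maximal once $X$ is polynomially bounded. We now control $X$ by second derivatives in polynomially many directions that do not depend on $V$. Write
$$\partial_U^2\log f=\partial_t^2\log f_{V+tU,m}(\lambda)\big|_{t=0}.$$

**Proposition 7.** *For each integer $r\ge2$ there is a nonempty set $\mathcal U_r$ of at most $r^C$ elements of the unit ball of $L^\infty(K;\mathbb R)$, depending only on $K$ and $r$, with the following property. Fix $b$ and $m$, and let $r$ be large. If $\|V\|_\infty\le b$, $|\lambda|=r$, $\operatorname{Im}\lambda\ge0$ and $f_{V,m}(\lambda)\ne0$, then*
$$\|T(I-mWT)^{-1}\|\le r^C\Bigl(1+\max_{U\in\mathcal U_r}|\partial_U^2\log f|\Bigr).$$
*If $K$ is a convex body, the $U\in\mathcal U_r$ can be chosen in $C^\infty(\mathbb R^d)$, supported in $K$, with $\|U\|_{C^j}\le C_jr^{Cj}$.*

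*Proof.* We use Auerbach's lemma combined with the Hahn–Banach theorem: every finite-dimensional subspace of real or complex $L^1$ has a basis $e_i$ for which there are $\psi_i\in L^\infty$ with
$$\|e_i\|_{L^1}=\|\psi_i\|_\infty=1,\qquad\int\psi_ie_j=\delta_{ij}.$$

**Step 1: the directions.** Set $\ell=\lceil C_0(1+r)\rceil$, $k=2\ell^{d-1}$ and $h=r^{-4d}$. Cut $K$ into cells by a cubic grid of side $h$, discarding null cells. On each cell, take a real Auerbach system for the polynomials of degree $<2\ell$, and extend it by zero. List all the resulting pairs as $(e_i,\psi_i)$, $1\le i\le n$, where $n\le Ch^{-d}\ell^d$. Define
$$\mathcal U_r=\{(\psi_i+\psi_j)/2:\ 1\le i,j\le n\}.$$

For complex $U$ with $\|U\|_\infty\le1$, put $\tilde U=\sum_i(\int Ue_i)\psi_i$. Its coefficients have modulus at most $1$. Since the cells are disjoint, $\|\tilde U\|_\infty\le(2\ell)^d$. Moreover, $U$ and $\tilde U$ have the same integral against every function that is a polynomial of degree $<2\ell$ on each cell.

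**Step 2: differentiating the determinant.** Put $M=I-mWT$ and $X=TM^{-1}$. We may assume $\|X\|\ge1$. With $R'=R-mT$, define
$$G_0=R(I+VR)^{-1},\qquad G_1=R'(I+VR')^{-1}.$$
Each equals its own transpose. Their difference is
$$G=G_1-G_0=-m(I+RV)^{-1}TM^{-1}(I+VR)^{-1}. \tag{13}$$
Let $\gamma=\|G\|_2$, so that $\gamma\ge c\|X\|\ge c$. Lemma 5 gives $\|M^{-1}\|\le C\gamma$ and $\|G\|_1\le Cr^{d-1}\gamma$.

We have $I+(V+tU)R'=(I+tUG_1)(I+VR')$, and likewise for $R$ and $G_0$. Therefore
$$f_{V+tU,m}/f_{V,m}=\det\bigl(I+t(I+tUG_0)^{-1}UG\bigr),$$
and so
$$\partial_U^2\log f=-\operatorname{tr}(UGUG)-2\operatorname{tr}(UG_0UG).$$
Because $G$ has a symmetric kernel, $\operatorname{tr}(UGUG)=\beta(U,U)$, where
$$\beta(U,U')=\iint U(x)U'(y)\,G(x,y)^2\,dx\,dy.$$
Thus, for $\|U\|_\infty\le1$,
$$|\beta(U,U)|\le|\partial_U^2\log f|+Cr^{d-1}\gamma.$$
The proposition will therefore follow from
$$\max_{U\in\mathcal U_r}|\beta(U,U)|\ge r^{-10d^2}\gamma^2. \tag{14}$$

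**Step 3: approximating $G$.** Define $G^{(\ell)}$ by replacing the displayed factor $T$ in (13) by $T^{(\ell)}$, leaving $M$ unchanged. Its rank is at most $k$. By (7), $\|G-G^{(\ell)}\|_2\le Ce^{-r}\gamma$. Also
$$G^{(\ell)}=P-RVG^{(\ell)}, \tag{15}$$
where $P=(I+RV)G^{(\ell)}$ has range in the polynomials of degree $<\ell$, and $\|P\|_2\le C\gamma$.

Let $\Pi$ be the orthogonal projection of $L^2(K)$ onto the functions that are polynomials of degree $<\ell$ on each cell. Poincaré's inequality on the full cubes, together with (3), gives $\|(I-\Pi)R\|\le Ch$. By (15), $\|(I-\Pi)G\|_2\le Ch\gamma$. Since $\Pi$ and $G$ equal their transposes, the same bound holds for $G(I-\Pi)$.

Hence $G'=\Pi G^{(\ell)}\Pi$ has rank at most $k$ and satisfies $\|G-G'\|_2\le Ch\gamma$. Define $\beta'$ as we defined $\beta$, with $G'$ in place of $G$. By Cauchy–Schwarz,
$$|(\beta-\beta')(U,U')|\le Ch\gamma^2\|U\|_\infty\|U'\|_\infty. \tag{16}$$

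**Step 4: proof of (14).** The functions $G'(\cdot,y)^2$ lie in a subspace of $L^1(K)$ of dimension at most $k^2$. Expand them in an Auerbach basis of that subspace, with dual functions $\phi_i$. This gives
$$\frac{\gamma^2}2\le\iint|G'(x,y)|^2dx\,dy\le\sum_i\int\Bigl|\int\phi_i(x)G'(x,y)^2dx\Bigr|dy.$$
So there are $U,U'$ in the complex unit ball of $L^\infty(K)$ with $|\beta'(U,U')|\ge\gamma^2/(2k^2)$.

In each variable, $G'(x,y)^2$ is a polynomial of degree $<2\ell$ on each cell. Hence $\beta'(\tilde U,\tilde U')=\beta'(U,U')$. Since $h\ell^{2d}k^2=O(r^{-2})$, (16) gives
$$|\beta(\tilde U,\tilde U')|\ge\gamma^2/(4k^2).$$
Thus $|\beta(\psi_i,\psi_j)|\ge\gamma^2/(4k^2n^2)$ for some $i,j$. By polarization, some $U\in\mathcal U_r$ has $|\beta(U,U)|\ge\gamma^2/(12k^2n^2)$. As $k^2n^2=O(r^{8d^2+4d-2})$, this proves (14).

**Step 5: smooth directions.** Let $K$ be a convex body, and put $\epsilon=r^{-11d^3}$. Let $K_\epsilon$ be the set of points at distance $>2\epsilon$ from the complement of $K$. Replace each $U\in\mathcal U_r$ by $U^\epsilon=\varphi_\epsilon*(U1_{K_\epsilon})$, where $\varphi_\epsilon$ is a standard even mollifier. For $u\in W^{1,1}(K)$, Sobolev's inequality gives
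$$\Bigl|\int(U-U^\epsilon)u\Bigr|\le\int_{K\setminus K_\epsilon}|u|+\int_{K_\epsilon}|u-\varphi_\epsilon*u|\le C\epsilon^{1/d}\|u\|_{W^{1,1}(K)}.$$

Polynomials $p$ of degree $<\ell$ satisfy Markov's inequality $\|\nabla p\|_{L^2(K)}\le C\ell^2\|p\|_{L^2(K)}$ [D]. With (15) and (3), this gives $\|\nabla_xG^{(\ell)}\|_{L^2(K\times K)}\le Cr^2\gamma$. Take $u=G^{(\ell)}(\cdot,y)^2$ above and integrate in $y$. We obtain
$$|\beta(U,U)-\beta(U^\epsilon,U^\epsilon)|=|\beta(U-U^\epsilon,U+U^\epsilon)|\le C(\epsilon^{1/d}r^2+e^{-r})\gamma^2.$$
This is $o(r^{-10d^2})\gamma^2$. So (14) holds for the smoothed family, up to a factor $1/2$. ∎

## 5. Proof of Theorem 1(b)–(d)

**Lemma 8.** *Let $g$ be holomorphic with $|g|\le1$ on $\{|t|<3\}$. Let $t_0\in[-1,1]$, and suppose $H=-\log|g(t_0)|$ is finite. Then, for an absolute constant $C$,*
$$\int_{-1}^1\bigl(-\log|g|+|(\log g)''|^{1/3}\bigr)dt\le C(1+H).$$

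*Proof.* For each zero $z$ with $|z|\le2$, divide $g$ by the Blaschke factor $3(t-z)/(9-\bar zt)$. The quotient $g_1$ satisfies $|g_1|\le1$. Each factor has modulus at most $9/11$ at $t_0$, so there are at most $CH$ factors.

The function $-\log|g_1|$ is nonnegative and harmonic in $|t|<2$, and is at most $H$ at $t_0$. Harnack's inequality and interior estimates give $-\log|g_1|+|(\log g_1)''|\le CH$ on $[-1,1]$. Finally, $x^{1/3}$ is subadditive, and each Blaschke factor contributes at most $C$ to the integral, since $\log|t-z|$ and $|t-z|^{-2/3}$ have uniformly bounded integrals. ∎

**Proof of (b).** List the sets $\mathcal U_2,\mathcal U_3,\dots$ consecutively as $U_1,U_2,\dots$. The indices belonging to $\mathcal U_r$ satisfy $r-1\le i\le r^C$. Take independent random variables $\xi_0$, uniform on $[1/2,1]$, and $\xi_1,\xi_2,\dots$, uniform on $[-1,1]$. Set
$$Z=\xi_0\sum_{i\ge1}i^{-2}\xi_iU_i .$$
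This is a continuous function on a compact product space, so its law $\mathbb P$ has compact support.

Fix $V_0$ and $m$. Let $V=V_0+Z$ and $\lambda=re^{i\theta}$, where $r$ is a large integer. By (9), there is $C_1$ such that
$$H(V',\lambda):=C_1r^d-\log|f_{V',m}(\lambda)|\ge0\qquad\text{whenever }\|V'\|_\infty\le\|V_0\|_\infty+6.$$
By (5) and $N_{V_0,m}\ge0$, we have $\int_0^\pi H(V_0,\lambda)\,d\theta\le Cr^d$.

Apply Lemma 8 to $e^{-C_1r^d}f_{V,m}(\lambda)$ as a function of $\xi_0$, with $t_0=0$. This gives
$$\mathbb E\,H(V,\lambda)\le C(1+H(V_0,\lambda)).$$
Apply it again in the variable $\xi_i$, and average over $t_0\in[-1,1]$. Since $\partial_{\xi_i}^2=\xi_0^2i^{-4}\partial_{U_i}^2$, we get
$$\mathbb E\,|\partial_{U_i}^2\log f|^{1/3}\le Ci^{4/3}\bigl(1+\mathbb E\,H(V,\lambda)\bigr).$$
Therefore $Y_r(\theta)=\sum_{U\in\mathcal U_r}|\partial_U^2\log f|^{1/3}$ satisfies $\mathbb E\int_0^\pi Y_r\,d\theta\le r^p$ for some $p$.

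Put $y_r=r^{-p-2}Y_r$. By the Borel–Cantelli lemma, almost surely $\int_0^\pi y_r\,d\theta\le1$ for all large integers $r$. Except at the finitely many $\theta$ where $f_{V,m}(\lambda)=0$, Proposition 7 gives $L\le r^C(1+y_r)^3$ in Lemma 5. So (11) yields
$$F_K(\lambda)-\log|f_{V,m}(\lambda)|\le Cr^{d-1}(\log r)\bigl(1+\log(1+y_r)\bigr)^d\le C'r^{d-1}(\log r)(1+y_r).$$

Integrating in $\theta$, and using (5) and part (a), proves (2) for integer $r$. Monotonicity of $N_{V,m}$ and (12) extend it to all $r$. There are only countably many $m$, so almost surely (2) holds for all of them.

Finally, for $0<\eta<1$,
$$\frac{N_{V,m}(r)-N_{V,m}(\eta r)}{\log(1/\eta)}\le n_{V,m}(r)\le\frac{N_{V,m}(r/\eta)-N_{V,m}(r)}{\log(1/\eta)}. \tag{17}$$
Since $N_{V,m}(r)\asymp r^d$, a small fixed $\eta$ gives $n_{V,m}(r)\asymp r^d$. ∎

**Proof of (c).** The potentials satisfying (2) are dense in $L^\infty(K;\mathbb F)$. Indeed, to approximate $V$, apply (b) with $V_0=V-Z_0$, where $Z_0\in\operatorname{supp}\mathbb P$.

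Choose $r_j\to\infty$ such that $r_j^{-d}\mathcal N_K(r_j)$ tends to $\tau=\limsup r^{-d}\mathcal N_K(r)$. The map $V\mapsto\Phi_{V,m}(r_j)$ is continuous on the open set where $r_j>r_0(\|V\|_\infty)$. To see this, factor out the zeros of $f_{V,m}$ near the semicircle. They vary continuously by Hurwitz's theorem, and $z\mapsto\int_0^\pi\log|r_je^{i\theta}-z|\,d\theta$ is continuous.

Hence each set
$$\bigcup_{j\ge n}\bigl\{V:\ r_j>r_0(\|V\|_\infty),\ \Phi_{V,m}(r_j)>(\tau-1/n)r_j^d\bigr\}$$
is open. It is dense because it contains every $V$ satisfying (2). By (5) and (a), the intersection over all $m$ and $n$ is the required $G_\delta$ set. ∎

**Proof of (d).** Use the smooth directions of Proposition 7, with weights $i^{-2}e^{-(\log i)^2}$ in place of $i^{-2}$. Since $\|U_i\|_{C^j}\le C_j(i+1)^{Cj}$, the series for $Z$ converges in $C^\infty$. In the proof of (b), $r^p$ becomes $e^{C\log^2r}$, so the factor $\log r$ becomes $\log^2r$. Nothing else changes. ∎

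## 6. Proof of Theorem 1(e)

For $\operatorname{Im}z>0$, using the principal square root, put
$$g(z)=\operatorname{Re}\sqrt{1-z^2}+\log\Bigl|\frac z{1+\sqrt{1-z^2}}\Bigr|,\qquad g_+=\max(g,0).$$
Stefanov's constant is $c_d=\frac d{2\pi}\int_0^\pi h_d(\theta)\,d\theta$, where
$$h_d(\theta)=\frac4{(d-2)!}\int_0^\infty\frac{g_+(te^{i\theta})}{t^{d+1}}\,dt;$$
see [Cu, (2.4)].

By translation invariance, assume the ball is centred at $0$. Expansion in spherical harmonics shows that the singular values of $T(\lambda)$ are
$$\sigma_\nu=\pi\int_0^a|J_\nu(\lambda t)|^2\,t\,dt,\qquad\nu\in d/2-1+\mathbb N_0,$$
with multiplicities $\frac2{(d-2)!}\nu^{d-2}+O(\nu^{d-3})$.

We use two consequences of Olver's uniform asymptotics [O].

- For fixed $z$ with $\operatorname{Im}z>0$, we have $\nu^{-1}\log|J_\nu(\nu z)|\to g(z)$.
- The positive zeros $j_{\nu,s}$ of $J_\nu$, which all exceed $\nu$, have counting function $\nu w(x/\nu)+O(1)$, uniformly for $x\ge\nu\ge\nu_0$. Here $\pi w(x)=\sqrt{x^2-1}-\arccos(1/x)$.

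Let $\arg z=\theta\in(0,\pi)$. On $[\nu,\infty)$, the function $x\mapsto\log|1-z^2/x^2|$ has at most two intervals of monotonicity. Its values lie between $2\log\sin\theta$ and $\log(1+|z|^2)$. Take logarithms in
$$J_\nu(z)=\frac{(z/2)^\nu}{\Gamma(\nu+1)}\prod_s\Bigl(1-\frac{z^2}{j_{\nu,s}^2}\Bigr).$$
Stirling's formula and integration by parts give
$$\log|J_\nu(z)|=\nu\tilde g(z/\nu)+O\Bigl(\log\frac{2+\nu+|z|}{\sin\theta}\Bigr),$$
where $\tilde g(z)=\log(e|z|/2)+\int_1^\infty\log|1-z^2/x^2|\,dw(x)$. The first of Olver's facts shows that $\tilde g=g$.

Now let $\lambda=re^{i\theta}$. We have
$$0\le t\partial_t\bigl[\nu g(t\lambda/\nu)\bigr]=\operatorname{Re}\sqrt{\nu^2-t^2\lambda^2}\le\nu+tr.$$
Fix a large $C_2$. Use monotonicity for an upper bound on $\sigma_\nu$, and the interval $[a-1/r,a]$ for a lower bound. For $\nu_0\le\nu\le C_2r$, this gives
$$\log(1+\sigma_\nu)=2\nu g_+(a\lambda/\nu)+O(\log(r/\sin\theta)).$$

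The indices $\nu<\nu_0$ contribute $O(r)$ to $F_K$. For $\nu>C_2r$ we have $g_+(a\lambda/\nu)=0$, and these indices contribute $O(1)$, because $|J_\nu(z)|\le e^{|z|}|z/2|^\nu/\Gamma(\nu+1)$. The function $\nu\mapsto\nu g_+(a\lambda/\nu)$ is nonincreasing and at most $ar$. So we may replace the sum over $\nu$ by an integral:
$$F_K(re^{i\theta})=h_d(\theta)a^dr^d+O\bigl(r^{d-1}\log(r/\sin\theta)\bigr).$$
Integration in $\theta$ gives the formula for $\mathcal N_K$. The formula for $n_{V,m}$ follows from (17) with $\eta=1-(r^{-1}\log r)^{1/2}$. ∎

## 7. A lemma on holomorphic functions

Let $\Omega=\{|\zeta|<1,\ \operatorname{Im}\zeta>0\}$ and $\Sigma=[1/4,1/2]$.

**Lemma 9.** *Let $r_n\to\infty$. Let $f_n$ be holomorphic near $\{r_0\le|\lambda|\le r_n,\ \operatorname{Im}\lambda\ge0\}$, with $\log|f_n|\le Cr_n^d$ on this set. Suppose that on $r_n\Sigma$, $f_n$ has a continuous logarithm which is uniformly $o(r_n^d)$. Put $u_n(\zeta)=r_n^{-d}\log|f_n(r_n\zeta)|$. Assume one of the following:*

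*(i) $f_n$ has $o(r_n^d)$ zeros in the open half-annulus;*

*(ii) $\limsup_n\max_Du_n\le0$ for every compact $D\subset\Omega$.*

*Then $u_n\to0$ in $L^1_{\rm loc}(\Omega)$, and (ii) holds.*

*Proof.* Put
$$g_n(\zeta)=\frac1{2\pi i}\int_\Sigma\frac{\log f_n(r_nt)}{t-\zeta}\,dt.$$
Then $|g_n(\zeta)|\le o(r_n^d)\log(2+1/|\operatorname{Im}\zeta|)$. Define $\tilde f_n(\zeta)$ to be $f_n(r_n\zeta)e^{-g_n(\zeta)}$ above the real axis and $e^{-g_n(\zeta)}$ below it. By the Plemelj formula, $\tilde f_n$ is holomorphic across the interior $\Sigma^\circ$ of $\Sigma$.

Let $\tilde\Omega=\Omega\cup\Sigma^\circ\cup\{\operatorname{Im}\zeta<0\}$, a connected open set, and let $\tilde u_n=r_n^{-d}\log|\tilde f_n|$. Near any compact subset of $\tilde\Omega$, these functions are defined and subharmonic for large $n$. Also $\tilde u_n-1_\Omega u_n\to0$ in $L^1_{\rm loc}(\tilde\Omega)$. By the sub-mean inequality, the $\tilde u_n$ are locally uniformly bounded above. They tend to $0$ in the lower half-plane.

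By [H, Theorem 4.1.9], every subsequence has a further subsequence converging in $L^1_{\rm loc}(\tilde\Omega)$ to a subharmonic function $u$. This $u$ vanishes in the lower half-plane. In case (i), $u$ is harmonic. In case (ii), $u\le0$, so $u$ attains an interior maximum. In both cases $u\equiv0$. Finally, (ii) follows from Hartogs' lemma, which is part of the same theorem in [H]. ∎

## 8. Proof of Theorem 2

Take $K=\operatorname{supp}V$. Let $\mu_j(\lambda)$ be the eigenvalues of $-WT$, repeated by algebraic multiplicity and ordered by decreasing modulus. Then $f_{V,m}=\prod_j(1+m\mu_j)$. Weyl's inequality and (9) give
$$\sum_j\log(1+L|\mu_j(\lambda)|)\le C(|\lambda|+\log L)^d\qquad(L\ge2,\ |\lambda|\ge r_0). \tag{18}$$
Put $E(\lambda)=\sum_j\log(1+|\mu_j(\lambda)|)$. We show that too many exceptional sheets would force $E$ to be small, and that unitarity forbids this.

**Step 1: the real axis.** For $t\ge r_0$, the nonzero $\mu_j(t)$ are the nonzero eigenvalues of $A=-i\mathcal EW\mathcal E^*$. Since $V$ is real, $W-W^*=-W^*TW$. Hence $A+A^*=-A^*A$, so the scattering matrix $I+A$ is unitary. In particular $A$ is normal. With (4), this gives
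$$|1+\mu_j|=1,\qquad|\mu_j|\le C/t,\qquad\sum_j|\mu_j|\le Ct^{d-2}. \tag{19}$$

The image of surface measure on $S^{d-1}\times S^{d-1}$ under $(\omega,\omega')\mapsto\omega-\omega'$ has density $c|\xi|^{-1}(4-|\xi|^2)^{(d-3)/2}$ on $|\xi|<2$. Therefore
$$\|\mathcal EV\mathcal E^*\|_2^2=ct^{2d-4}\iint|\hat V(t\omega-t\omega')|^2d\omega\,d\omega'\ge c't^{d-3}\int_{|\xi|\le t}\frac{|\hat V(\xi)|^2}{|\xi|}\,d\xi.$$
Since $\|W-V\|\le C/t$, we also have $\|\mathcal E(W-V)\mathcal E^*\|_2^2\le Ct^{d-5}$. As $V\ne0$, it follows that $\sum_j|\mu_j|^2\ge ct^{d-3}$ for large $t$.

By (19), for every $k$ this sum is at most $Ckt^{-2}+C|\mu_k|t^{d-2}$. So there is $c_1>0$ such that, for large $r$,
$$|\mu_k(t)|\ge c_1/r\qquad\text{for }t\in r\Sigma,\quad k=\lfloor c_1r^{d-1}\rfloor. \tag{20}$$

**Step 2: most sheets detect $E$.** Let $r_0\le|\lambda|\le r$. By (18) with $L=e^{3r}$, at most $C_3r^{d-1}$ eigenvalues satisfy $|\mu_j|\ge e^{-2r}$. Call these eigenvalues large. By (18) with $L=e^{2r}$, the moduli of the other eigenvalues sum to at most $Cr^de^{-2r}$.

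For each large eigenvalue, at most one integer $m$ satisfies $|m+1/\mu_j|<1/2$. Every other integer satisfies $|\mu_j|\le2|1+m\mu_j|$, and hence
$$1+|\mu_j|\le(3+2|m|)\,|1+m\mu_j|.$$
Thus, for large $r$, all but at most $C_3r^{d-1}$ of the integers with $|m|\le e^r$ satisfy
$$E(\lambda)\le\log|f_{V,m}(\lambda)|+C_3r^{d-1}\log(3+2|m|)+1. \tag{21}$$

**Step 3: failure of the theorem makes $E$ small.** Suppose that, with $C=C_3$, no $c>0$ works. Then there are $r_n\to\infty$ and sets $\mathcal M_n$ of more than $C_3r_n^{d-1}$ nonzero integers such that
$$|m|\le e^{r_n/n},\qquad n_{V,m}(r_n)\le r_n^d/n\qquad(m\in\mathcal M_n).$$

Choose any $m_n\in\mathcal M_n$. We check that Lemma 9(i) applies to $f_{V,m_n}$. The upper bound follows from (18). On $r_n\Sigma$, (19) shows that $1+m\mu_j$ is nonreal unless $\mu_j=0$, and that
$$|1+m\mu_j|^2=1+m(m-1)|\mu_j|^2\ge1.$$
So, with the principal branch, $\operatorname{tr}\operatorname{Log}(I+mA)$ is a continuous logarithm of $f_{V,m}$. Moreover $|\operatorname{Log}(1+m\mu_j)|\le C\log(1+|m\mu_j|)$. By Weyl's inequality, (4) and (8), this logarithm is $O(r_n^{d-1}\log(2|m_n|))=o(r_n^d)$.

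Thus conclusion (ii) of Lemma 9 holds. Since the choice of $m_n$ was arbitrary, it holds uniformly over $m\in\mathcal M_n$. At each $\lambda$, some $m\in\mathcal M_n$ satisfies (21). Therefore
$$r_n^{-d}E(r_n\zeta)\to0\quad\text{locally uniformly in }\Omega. \tag{22}$$

**Step 4: contradiction.** Let $k=\lfloor c_1r_n^{d-1}\rfloor$, and let $P_n(\lambda)$ be the coefficient of $\tau^k$ in
$$\det\bigl(I-WT-\tau(WT)^2\bigr)=\prod_j(1+\mu_j-\tau\mu_j^2).$$
The function $P_n$ is holomorphic. Cauchy's estimate on $|\tau|=1$ gives $\log|P_n|\le2E$.

On $r_n\Sigma$, unitarity gives $-\mu_j^2=(1+\mu_j)|\mu_j|^2$. Hence
$$P_n=\det(I+A)\sum_{j_1<\dots<j_k}|\mu_{j_1}\cdots\mu_{j_k}|^2.$$
By (19) and (20), the sum lies between $(c_1/r_n)^{2k}$ and $e^{Cr_n^{d-2}}$. So $P_n$ has a continuous logarithm of size $O(r_n^{d-1}\log r_n)$ on $r_n\Sigma$. By (18), (22) and Lemma 9(ii),
$$r_n^{-d}\log|P_n(r_n\zeta)|\to0\quad\text{in }L^1_{\rm loc}(\Omega). \tag{23}$$

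On the other hand, fix $\eta>0$ and let $r_0\le|\lambda|\le\eta r_n$. Cauchy's estimate on $|\tau|=e^{2\eta r_n}$, together with (18), gives
$$\log|P_n(\lambda)|\le-2\eta r_nk+2\sum_j\log(1+e^{\eta r_n}|\mu_j|)\le(-c_1\eta+C\eta^d)r_n^d$$
for large $n$. Since $d\ge2$, the coefficient on the right is negative for small $\eta$. This contradicts (23). ∎

## 9. Proof of Theorem 3

The upper bound follows from Theorem 1(a) and (17). We prove the lower bound for $V$. For $-V$, only the sign in (24) changes.

Take $K=\operatorname{supp}V$ and $\lambda=i\sigma$, with $\sigma$ large. Put $w=|V|^{1/2}$ and $\vartheta=V/|V|$, with $\vartheta=0$ where $V=0$. Then $W=wW_0w$, where
$$W_0=(I+\vartheta wRw)^{-1}\vartheta=\vartheta+O(1/\sigma).$$
Hence $f_{V,m}(i\sigma)=\det M$, where $M=I-mW_0\tilde T$ and $\tilde T=wT(i\sigma)w$. Because $d$ is even, $\tilde T$ is skew-adjoint.

Every $\tilde Tv$ has the form $wu$, where $\Delta u=\sigma^2u$ on $\mathbb R^d$. By hypothesis, there is $0\le\chi\in C_c^\infty(O)$ such that $\operatorname{Re}V\ge c|V|-C\chi$ everywhere, and $\operatorname{Re}V\ge\delta$ on $\operatorname{supp}\Delta\chi$. Take $\chi=0$ if $O$ is empty. Since $\Delta|u|^2\ge2\sigma^2|u|^2$,
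$$2\sigma^2\int\chi|u|^2\le\int(\Delta\chi)|u|^2\le C\|wu\|^2.$$
It follows that, for large $\sigma$,
$$\operatorname{Re}\langle W_0\tilde Tv,\tilde Tv\rangle\ge c\|\tilde Tv\|^2. \tag{24}$$

By skew-adjointness,
$$\operatorname{Re}\langle Mv,\tilde Tv\rangle=-m\operatorname{Re}\langle W_0\tilde Tv,\tilde Tv\rangle.$$
So $\|\tilde Tv\|\le C\|Mv\|$. Thus $M$ is injective, hence invertible by the Fredholm alternative, and $\|\tilde TM^{-1}\|\le C$.

Choose $\delta_1\in(0,1)$ so that $K'=\{|V|\ge\delta_1\}$ has positive measure. Then $s_j(\tilde T)\ge\delta_1s_j(T_{K'})$. By (11),
$$\delta_1F_{K'}(i\sigma)\le\log|f_{V,m}(i\sigma)|+C\sigma^{d-1}. \tag{25}$$

Suppose $n_{V,m}(r_n)=o(r_n^d)$ for some $r_n\to\infty$. Lemma 9(i) and (25) give $F_{K'}(i\sigma)=o(r_n^d)$ uniformly on $[\epsilon r_n,r_n/2]$, for each $\epsilon>0$. By (9), the same holds on $[0,r_n/2]$. By (4) and evenness, $F_{K'}=o(r_n^d)$ on both coordinate axes in the disc $|\lambda|\le r_n/2$.

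Fix a small $\eta>0$, and take $v_k$ from Lemma 6 for the set $K'$ and $r=\eta r_n$. On the axes, $v_k\le o(r_n^d)$. On the circle $|\lambda|=r_n/2$,
$$v_k\le Ckr_n\le C'\eta^{d-1}r_n^d.$$
In each quarter-disc, the arc has harmonic measure $O(\eta^2)$ at points of modulus $e\eta r_n$. The maximum principle and Lemma 6 therefore give
$$\kappa_d'|K'|\eta^d\le C\eta^{d+1}+o(1),$$
with $C$ independent of $\eta$. This is false for small $\eta$. ∎
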